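\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hd}{\dim_{\mathcal H}}
\newcommand{\wl}{\widetilde{\mathcal L}}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title[Jarn\'ik--Besicovitch on missing-digit sets]{A localized Jarn\'ik--Besicovitch theorem on missing-digit sets, with a phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the set of numbers whose expansion in base $b$ avoids $h$ given digits, and let $\kappa$ be its dimension. The Bugeaud--Durand conjecture predicts that the points of $K$ with irrationality exponent at least $v$ form a set of dimension $\max(\kappa-1+2/v,\,\kappa/v)$. This is known for $v$ close to $2$. We prove it for $K$, and for all its translates, whenever $v<b/(60h)$. When $b$ is large and $h\le b^{1/10}$, we prove the whole formula, on both sides of its phase transition, for the translate $K-\theta$ by almost every point $\theta$ of $K$. For the middle-third set we obtain the second branch, for such translates, when $v>4.65$. In all cases the exponent may be prescribed exactly, as a continuous function of the point.
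\end{abstract}

\maketitle

\section{Introduction}

The irrationality exponent of an irrational number $x$ is
$$v(x)=\sup\{v:\ |x-p/q|\le q^{-v}\text{ for infinitely many rationals }p/q\}.$$
We put $v(x)=1$ when $x$ is rational. By the theorem of Jarn\'ik and Besicovitch \cite{Ja,Be}, the set $\{x:v(x)\ge v\}$ has Hausdorff dimension $2/v$ for every $v\ge2$. Barral and Seuret \cite{BS} localized this statement: if $f\ge2$ is continuous, the solutions of $v(x)=f(x)$ in an interval form a set of dimension $2/\inf f$.

These theorems, like the ubiquity theory built on them, concern balls centred in the space under study, so that a ball can be contracted without leaving that space. The situation changes when $x$ must lie in a Cantor set, as in Mahler's problem \cite{Ma}. Most balls centred at rationals then miss the set after contraction, and one has to find out how many survive.

Fix an integer $b\ge3$ and a set $H\subset\{0,\dots,b-1\}$ of $h$ forbidden digits, with $1\le h\le b-2$. Let $\A$ be the set of the $N=b-h$ remaining digits, and
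$$K=\Big\{\sum_{t\ge1}x_tb^{-t}:\ x_t\in\A\Big\},\qquad \kappa=\hd K=\frac{\log N}{\log b}.$$
Let $\mu$ be the probability measure on $K$ under which the digits are independent and uniform in $\A$. Bugeaud and Durand \cite{BD} conjectured for the middle-third set, and the conjecture was extended to all such $K$ in \cite{Yu,CVY}, that for every $v\ge2$
\begin{equation}\label{conj}
\hd\{x\in K: v(x)\ge v\}=D(v):=\max\Big(\kappa-1+\frac2v,\ \frac\kappa v\Big).
\end{equation}
The first term is what randomly placed rationals would give. The second comes from the rationals with denominator $b^n$ lying at $K$. The function $D$ is continuous and strictly decreasing, and it has a phase transition at
$$v_c=\frac{2-\kappa}{1-\kappa}.$$

The left side of \eqref{conj} lies between $\kappa/v$ and $2\kappa/v$ \cite{LSV,PV}. Yu \cite{Yu} proved \eqref{conj} for $v$ close to $2$ when the Fourier $\ell^1$ dimension of $\mu$ is large, and Chow, Varj\'u and Yu \cite{CVY} reached small bases. The equidistribution theorem of B\'enard, He and Zhang \cite{BHZ} then led, through the work of Chen \cite{Ch} and of He and Liao \cite{HL1}, to a result of which the following is a special case.

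\begin{theorem}[He and Liao \cite{HL2}]
For each $K$ there is $\ep_K>0$ such that \eqref{conj} holds for $2<v<2+\ep_K$.
\end{theorem}

To our knowledge, the second branch of $D$ has not been established for any self-similar subset of the line when all rationals are allowed. Bugeaud and Durand obtained the full function $D$ in a model where the rationals are replaced by random points. They also considered the true rationals and a Lebesgue-typical translate of $K$. There the second branch disappears, since such a translate has no point of exponent greater than $2/(1-\kappa)$.

We keep the true rationals and move the origin to a point $\theta$ \emph{of $K$}. The self-similar set $K-\theta$ still contains $N^n$ fractions with denominator $b^n$, so both mechanisms behind \eqref{conj} are present. For $\theta\in\R$, an open interval $I$ meeting $K$, and a continuous function $f:K\to[2,\infty)$, set
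\begin{align*}
\mathcal L(\theta,I,f)&=\{x\in K\cap I:\ v(x-\theta)\ge f(x)\},\\
\wl(\theta,I,f)&=\{x\in K\cap I:\ v(x-\theta)= f(x)\}.
\end{align*}
The localized form of \eqref{conj} reads
\begin{equation}\label{result}
\hd\mathcal L(\theta,I,f)=\hd\wl(\theta,I,f)=D\Big(\inf_{K\cap I}f\Big).
\end{equation}
Our main theorem establishes it with no restriction on the exponents.

\begin{theorem}\label{main}
There is an absolute constant $b_0$ with the following property. Assume that $b\ge b_0$ and $h\le b^{1/10}$. Then for $\mu$-almost every $\theta$, formula \eqref{result} holds for every $I$ and every continuous $f:K\to[2,\infty)$. In particular, for these $\theta$ and all $v\ge2$,
$$\hd\{x\in K-\theta:\ v(x)=v\}=\max\Big(\kappa-1+\frac2v,\ \frac\kappa v\Big).$$
\end{theorem}

The second theorem involves no randomness. With $\theta=0$ it proves the conjecture \eqref{conj} itself on an explicit range of exponents.

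\begin{theorem}\label{every}
For every $K$ and every $\theta\in\R$, formula \eqref{result} holds for every $I$ and every continuous $f$ with $2\le f<b/(60h)$.
\end{theorem}

No structure is required of the set $H$. For one missing digit this range grows linearly with $b$, while $v_c\sim b\log b$. For instance, let $K$ consist of the numbers with no digit $500$ in base $1000$. Then the solutions of $v(x)=2+10x$ are dense in $K$, and those lying in $I$ have dimension $\kappa-1+1/(1+5\inf(K\cap I))$.

For the middle-third set, where $v_c=3.709\ldots$, we obtain the second branch of $D$ outside a bounded interval.

\begin{theorem}\label{third}
Let $b=3$ and $H=\{1\}$. For $\mu$-almost every $\theta$, formula \eqref{result} holds for every $I$ and every continuous $f>4.65$.
\end{theorem}

We do not prove the full conjecture. For $\theta=0$ our results say nothing beyond $v=b/(60h)$, and the constant $b_0$ produced by our proof is very large.

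Let us describe the method. The Fourier coefficients of the uniform measure on the fractions of denominator at most $Q$ are essentially bounded by $1/Q$. This fact underlies \cite{Ka} and \cite{Yu,CVY}. The latter papers combine it with the $\ell^1$ norm of $\widehat\mu$, to which every digit position contributes. For Theorem \ref{every} we instead sieve out the forbidden digits by truncated inclusion--exclusion, as in Brun's pure sieve, so that only $O(\log Q)$ positions are constrained at a time.

This use of Fourier coefficients cannot count fractions with an error below $Q$. At $v=v_c$ the expected number of fractions near $K$ is only $Q^\kappa$, so Theorem \ref{main} has to pass this barrier. After averaging over $\theta$, we split the digits into a short block and a long one. The long block is just short enough for Fourier analysis. The short block is replaced by a trigonometric polynomial of small norm. The remainder is controlled by different information, namely the spacing of the fractions and their invariance under multiplication by $b$.

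Section \ref{seccond} introduces two conditions on $(\theta,v)$. Sections \ref{seclow} and \ref{secup} show that they imply \eqref{result}. Section \ref{secexa} contains the arithmetic: it verifies the conditions in the settings of the three theorems.

\section{Definitions and two conditions on the translate}\label{seccond}

\subsection{Notations}

We identify $\T=\R/\Z$ with $[0,1)$ and write $\|x\|$ for the distance from $x$ to $\Z$. We put $e(x)=e^{2\pi ix}$ and $\sinc x=\sin(\pi x)/(\pi x)$, and we recall that $\sum_{m\in\Z}\sinc^2(x+m)=1$. The $t$-th digit of $x\in\T$ is $x_t=\lfloor b^tx\rfloor\bmod b$. Implied constants may depend on $K$ and on fixed parameters such as $v,s,\ep$, but never on $Q$, $L$ or $\theta$.

For a word $w$ over $\A$, of length $|w|$, the cylinder $K_w$ is the set of points of $K$ whose digit sequence starts with $w$. Let $E_L\subset\T$ be the set of points whose first $L$ digits belong to $\A$, and
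$$\rho=h/b,\qquad M_L=(b/N)^L=b^{(1-\kappa)L},\qquad \Phi_L=M_L\one_{E_L}.$$
Thus $\int\Phi_L=1$. Let $\chi_L$ be the indicator function of the closed $b^{-L}$-neighbourhood of $K$ in $\T$. Multiplication by $b$ on $\T$ preserves $K$ and $\mu$.

For real $Q\ge1$, let $\mathcal R_Q\subset\T$ be the set of rationals with reduced denominator at most $Q$. Let $\mathcal F_Q\subset \mathcal R_Q$ consist of those whose denominator is prime to $b$.

\subsection{Condition $\mathcal C_1$: few rationals near the set}

We say that $\mathcal C_1(\theta,v)$ holds if, for every $\ep>0$ and every sufficiently large power $Q$ of $2$,
$$\sum_{y\in\mathcal R_Q}\chi_L(\theta+y)\le Q^{vD(v)+\ep},\qquad\text{where }L=\lfloor v\log_bQ\rfloor .$$
Note that $vD(v)=\max(2-v(1-\kappa),\kappa)$.

\subsection{Condition $\mathcal C_2$: well spread rationals near the set}

\begin{definition}
Property $\mathcal P(\theta,v,s,C)$ holds if there are a constant $B$ and infinitely many $L$ for which some probability $\pi$ on $\A^L$ satisfies:
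\begin{enumerate}
\item for every word $u$ with $|u|\le L$, the words starting with $u$ have total mass at most $Cb^{-s|u|}$;
\item if $\pi(z)>0$, there is a rational $y$ with denominator at most $Bb^{L/v}$ such that $|x-\theta-y|\le2b^{-L}$ for all $x\in K_z$.
\end{enumerate}
\end{definition}

The set of $\theta$ with this property is Borel. Since $B$ may depend on $\theta$, this set is invariant under rational translations.

We say that $\mathcal C_2(\theta,v)$ holds if, for every $s\in(0,D(v))$, there is $C\ge1$ such that $\mathcal P(b^m\theta,v,s,C)$ holds for all $m\ge0$.

\begin{theorem}\label{crit}
Let $J\subset(2,\infty)$ be an open interval. Assume that $\mathcal C_1(\theta,v)$ and $\mathcal C_2(\theta,v)$ hold for all rational $v\in J$. Then \eqref{result} holds for every $I$ and every continuous $f:K\to J$. If $\inf J=2$, then $f$ may also take the value $2$.
\end{theorem}

\subsection{Preliminary results}

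\begin{lemma}\label{farey}
Let $\mathcal S$ be $\mathcal R_Q$ or $\mathcal F_Q$. Then $\#\mathcal S\asymp Q^2$, the points of $\mathcal S$ are $Q^{-2}$-separated, and for every $\ep>0$ and every integer $k\neq0$,
\begin{equation}\label{decay}
\frac1{\#\mathcal S}\sum_{y\in\mathcal S}e(ky)\ll \frac{|k|^\ep}Q.
\end{equation}
Multiplication by $b$ permutes $\mathcal F_Q$.
\end{lemma}

\begin{proof}
The Ramanujan sum of modulus $q$ is bounded by $\gcd(q,k)$. The sum of $\gcd(q,k)$ over $q\le Q$ is at most $Q$ times the number of divisors of $k$. This gives \eqref{decay}. The other statements are standard.
\end{proof}

If $g:\T\to\R$ depends only on the first $L$ digits, put
$$\widetilde g(k)=b^{-L}\sum_{0\le a<b^L}g(ab^{-L})e(-kab^{-L}).$$
Its Fourier coefficients satisfy $|\widehat g(k)|=|\widetilde g(k)\sinc(k/b^L)|$. Estimates of the following kind are familiar in problems on prescribed digits, see for instance \cite{Bo,CVY}.

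\begin{lemma}\label{blocks}
Let $0=t_0<\dots<t_r=L$ and $B_i=b^{t_i-t_{i-1}}$. Let $g(x)=\prod_i\phi_i(d_i)$, where $d_i\in[0,B_i)$ is the integer written with the digits $x_{t_{i-1}+1},\dots,x_{t_i}$. For $p>0$,
$$\sum_{k\bmod b^L}|\widetilde g(k)|^p\le\prod_{i=1}^r\ \sup_{\xi\in\R}\sum_{0\le d'<B_i}\Big|\frac1{B_i}\sum_{0\le d<B_i}\phi_i(d)\,e\Big(-\frac{d(\xi+d')}{B_i}\Big)\Big|^p .$$
\end{lemma}

\begin{proof}
We have $\widetilde g(k)=\prod_iB_i^{-1}\sum_d\phi_i(d)e(-dk/b^{t_i})$, and the $i$-th factor depends only on $k\bmod b^{t_i}$. Write $k=k'+b^{t_{r-1}}d'$ and sum first over $d'$, which affects only the last factor. Then proceed by induction on $r$.
\end{proof}

\section{Lower bound for the dimensions in Theorem \ref{crit}}\label{seclow}

Fix a cylinder $K_{w_0}\subset I$. As in \cite{BS}, we build a measure along which the approximation rate is adjusted at each generation. Better approximations will be excluded by the upper bound.

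\subsection{Construction of a measure}

Give mass $\nu(w_0)=1$ to $w_0$, the only word of generation $0$. Let $w$ be a word of generation $k$, and let $f_w=\max_{K_w}f$. Choose a rational $v_w\in J$ with $f_w<v_w<f_w+2^{-k}$, and put
$$s_w=(1-2^{-k-1})D(v_w)<\kappa.$$
Let $C$ be the constant given by $\mathcal C_2(\theta,v_w)$ for $s=s_w$.

First share the mass of $w$ equally among its extensions $w'\in\A^m$. Since $s_w<\kappa$, we can take $m>|w|$ so large that
$$\nu(w')\le C^{-1}b^{-s_wm}.$$
Next apply $\mathcal P(b^m\theta,v_w,s_w,C)$, with $L\ge k$ so large that $Bb^mb^{L/v_w}\le b^{L/f_w}$. The words $w'z$ with $\pi(z)>0$ are the descendants of $w$ in generation $k+1$, and we set $\nu(w'z)=\nu(w')\pi(z)$.

This defines a probability on digit sequences. Its image on $K_{w_0}$ is again denoted by $\nu$.

\subsection{Scaling properties of $\nu$}

Consider a sequence in the support, with sum $x$ and successive generations $w_0,w_1,\dots$. With $w=w_k$ and $m,L$ as above, its prefixes $u$ with $m\le|u|\le m+L$ satisfy
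$$\nu(u)\le C^{-1}b^{-s_wm}\cdot Cb^{-s_w(|u|-m)}=b^{-s_w|u|}.$$
This bound persists during the equal sharing which starts the next step, because there the mass is divided by $N=b^\kappa$ at each digit. By continuity, $s_{w_k}\to D(f(x))>0$. Hence $\nu$ has no atoms, and for $\nu$-almost every $x$ the $b$-adic intervals $I_n(x)$ containing $x$ satisfy
$$\liminf_{n\to\infty}\frac{\log\nu(I_n(x))}{\log b^{-n}}\ge D(f(x)).$$
Billingsley's lemma \cite[Section 1.4]{BP} states that a Borel set of positive measure on which this lower limit is at least $s$ has dimension at least $s$. Therefore
\begin{equation}\label{bill}
\nu(X)>0\ \text{ and }\ f\le r\text{ on }X\quad\Longrightarrow\quad \hd X\ge D(r).
\end{equation}

\subsection{The measure $\nu$ is carried by $\wl(\theta,I,f)$}

A point $x\in K_{w'z}$ has the form $(a+x')/b^m$ with $a\in\Z$ and $x'\in K_z$. Let $y$ be the rational associated with $z$. Then $(a+y)/b^m$ has denominator $q\le b^{L/f_w}$, and
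$$\Big|x-\theta-\frac{a+y}{b^m}\Big|\le 2b^{-L-m}\le b^{-L}\le q^{-f(x)}.$$
These errors tend to $0$ along the generations, and $x-\theta$ is irrational for $\nu$-almost every $x$. Thus $v(x-\theta)\ge f(x)$ almost everywhere.

For rationals $r<r'$ in $J$, the set $\{x\in K: f(x)\le r,\ v(x-\theta)\ge r'\}$ has dimension at most $D(r')<D(r)$, by \eqref{upper} below. It is therefore $\nu$-null, by \eqref{bill}. These sets cover $\{x:v(x-\theta)>f(x)\}$, so $\nu(\wl(\theta,I,f))=1$. Using \eqref{bill} once more, we get $\hd\wl(\theta,I,f)\ge D(f_{w_0})$. Finally, $f_{w_0}$ can be made arbitrarily close to $\inf_{K\cap I}f$.

\section{Upper bound for the dimensions}\label{secup}

Since $\wl(\theta,I,f)\subset\mathcal L(\theta,I,f)$, it remains to prove that
\begin{equation}\label{upper}
\hd\{x\in K:\ v(x-\theta)\ge r\}\le D(r)\qquad\text{for }r\in J\cup\{2\}.
\end{equation}
For $r=2$ this is clear, as $D(2)=\kappa$. Otherwise take a rational $v<r$ in $J$. If $x\in K$ and $v(x-\theta)\ge r$, then for infinitely many powers $Q$ of $2$ there is $y\in\mathcal R_Q$ with $\|x-\theta-y\|\le Q^{-v}$. Such a $y$ is counted in $\mathcal C_1(\theta,v)$. So the set in \eqref{upper} is covered infinitely often by families of at most $Q^{vD(v)+\ep}$ arcs of radius $Q^{-v}$, and its dimension is at most $D(v)+\ep/v$. Let $\ep\to0$ and $v\to r$. Theorem \ref{crit} is proved.

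\section{Translates satisfying the two conditions}\label{secexa}

\subsection{Arbitrary translates: a sieve on the digits}

Theorem \ref{every} follows from Theorem \ref{crit} and the next proposition.

\begin{proposition}\label{sieve}
If $2\le v\le b/(60h)$, then $\mathcal C_1(\theta,v)$ and $\mathcal C_2(\theta,v)$ hold for every $\theta\in\R$.
\end{proposition}

\begin{proof}
We have $v(1-\kappa)\le2\rho v\le1/30$. In particular $v<v_c$. Let $Q$ be large, $n=\log_bQ$ and $L=\lfloor vn\rfloor$. In this proof $\E$ is the average over $y\in\mathcal R_Q$.

For $g$ depending on the first $L$ digits, put
$$g^*(x)=b^L\int_0^{b^{-L}}g(x+t)\,dt,\qquad \|g\|_*=\sum_{k\bmod b^L}|\widetilde g(k)|.$$
The function $g^*$ is continuous and $|\widehat{g^*}(k)|=|\widetilde g(k)|\sinc^2(k/b^L)$. By \eqref{decay},
\begin{equation}\label{wiener}
\E\, g^*(\theta+y)=\int g+O\big(\|g\|_*Q^{-1+\ep}\big).
\end{equation}
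For $u\in\A^j$ with $j\le L$, let $g_u$ be the indicator function of the points of $E_L$ whose digits start with $u$. Put $\sigma(u)=M_L\,\E\, g_u^*(\theta+y)$. We claim that, uniformly in $\theta$ and $u$,
\begin{equation}\label{local}
\sigma(u)=(1+o(1))N^{-j}\qquad\text{for }j\le n/4 .
\end{equation}

For $S\subset\{j+1,\dots,L\}$, let $g_{u,S}$ be the indicator function of the points whose digits start with $u$ and belong to $H$ at every position in $S$. Set
$$g^{(r)}=\sum_{\#S\le r}(-1)^{\#S}g_{u,S},\qquad r\in\{r_0,r_0+1\},\quad r_0=\lceil n/8\rceil .$$
By the Bonferroni inequalities, $g_u$ lies between these two functions. Since $8e/60<1/e$, for large $Q$ we have $e\rho L/r_0\le1/e$ and $L/r_0\le b/7$. The integrals of the two functions thus differ by at most
\begin{equation}\label{bonf}
b^{-j}\binom{L}{r_0+1}\rho^{r_0+1}\le b^{-j}e^{-n/8}.
\end{equation}

We bound $\|g_{u,S}\|_*$ by Lemma \ref{blocks} with $p=1$. A prescribed digit contributes a factor $1$. A position in $S$ contributes at most $\sqrt h$, by the Cauchy--Schwarz inequality and Parseval's identity. A maximal run of $l$ free digits gives a Dirichlet kernel and contributes at most $3+l\log b$. There are at most $r+1$ such runs. By the inequality of arithmetic and geometric means,
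$$\|g_{u,S}\|_*\le b^{r/2}\Big(3+\frac{L\log b}{r+1}\Big)^{r+1}\le b^{r/2+2(r+1)}.$$
The number of sets $S$ is at most $(eL/r)^r\le b^r$. Hence $\|g^{(r)}\|_*\ll b^{7r/2}\ll Q^{1/2}$. On the other hand,
$$\int g_u=\frac{N^{-j}}{M_L}=b^{-j}(1-\rho)^{L-j}\ge b^{-j}e^{-n/30}\ge Q^{-1/3}.$$
This dominates both \eqref{bonf} and the error in \eqref{wiener} for $g^{(r)}$, and \eqref{local} follows.

We have $\chi_L(x)\le\sum_{|i|\le2}\one_{E_L}^*(x+ib^{-L})$. So \eqref{local} with $j=0$ gives
$$\sum_{y\in\mathcal R_Q}\chi_L(\theta+y)\ll Q^2/M_L\ll Q^{vD(v)},$$
which is $\mathcal C_1(\theta,v)$.

For $\mathcal C_2$, take $Q=b^{L/v}$ and $s=D(v)=\kappa-1+2/v$. The weights $\sigma(z)$, $z\in\A^L$, have total mass $1+o(1)$, and those of the words starting with $u$ add up to $\sigma(u)$. If $\sigma(z)>0$, then some $\theta+y$ is within $2b^{-L}$ of every point of $K_z$, modulo $1$. It remains to check that $\sigma(u)\ll b^{-sj}$ for $j=|u|\le L$. For $j\le n/4$ this follows from \eqref{local}. At smaller scales we use the separation of the fractions, as in \cite{HL1}. If $n/4<j\le2n$, then $K_u$ is covered by $O((Q^2b^{-j})^\kappa)$ intervals of length $Q^{-2}$, whence
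$$\sigma(u)\ll M_LQ^{-2}(Q^2b^{-j})^\kappa=b^{-sj}\,b^{(v-2)(n(1-\kappa)-j/v)}\le b^{-sj}.$$
Here we used $v(1-\kappa)\le1/4$. If $2n<j\le L$, then $\sigma(u)\ll M_LQ^{-2}=b^{-sL}\le b^{-sj}$. All constants are independent of $\theta$, so $\mathcal C_2(\theta,v)$ holds.
\end{proof}

\subsection{Translates by points of $K$: two general facts}

The first fact is the construction of \cite{LSV}, seen from $\theta$.

\begin{lemma}\label{badic}
If $\theta\in K$ and $v\ge v_c$, then $\mathcal C_2(\theta,v)$ holds.
\end{lemma}

\begin{proof}
Write $\theta=\sum\theta_tb^{-t}$ with $\theta_t\in\A$. For $n\ge1$ and $L=\lfloor vn\rfloor$, let $\pi$ be uniform on the words $z\in\A^L$ with $z_t=\theta_t$ for $n<t\le L$. A prefix of length $j\le L$ has mass at most $N^{-\min(j,n)}\le b^{-j\kappa/v}$. For $x\in K_z$, the number $x-\theta$ is within $b^{-L}$ of $\sum_{t\le n}(z_t-\theta_t)b^{-t}$. So $\mathcal P(\theta,v,\kappa/v,1)$ holds. The same applies to $b^m\theta$, which lies in $K+\Z$.
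\end{proof}

The second fact removes the factors that a denominator shares with $b$. Put
$$F_L(y)=\int\chi_L(\theta+y)\,d\mu(\theta),\qquad S(Q,L)=\sum_{y\in\mathcal F_Q}F_L(y).$$
Both are non-increasing in $L$. Below, $q_0$ runs over the integers up to $Q$ which divide a power of $b$, and $m(q_0)$ is the least $m$ with $q_0\mid b^m$. There are $O(Q^\ep)$ such integers, and $m(q_0)\le\log_2q_0$.

\begin{lemma}\label{coprime}
If $L\ge m(q_0)$ for all these $q_0$, then
$$\sum_{y\in\mathcal R_Q}F_L(y)\ll\sum_{q_0}q_0^\kappa\,S\big(Q/q_0,\,L-m(q_0)\big).$$
\end{lemma}

\begin{proof}
Every $y\in\mathcal R_Q$ has the form $a/q_0+y_1$ with $y_1\in\mathcal F_{Q/q_0}$. Fix $\theta$, $q_0$, $y_1$ and $m=m(q_0)$. The set $K$ is covered by $O(q_0^\kappa)$ intervals of length $1/q_0\ge b^{-L}$. So $O(q_0^\kappa)$ residues $a$ satisfy $\chi_L(\theta+y_1+a/q_0)=1$. If there is at least one, then $\chi_{L-m}(b^m\theta+b^my_1)=1$. Integrate in $\theta$ and sum over $y_1$, using that multiplication by $b^m$ preserves $\mu$ and $\mathcal F_{Q/q_0}$.
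\end{proof}

By Markov's inequality and the Borel--Cantelli lemma, $\mathcal C_1(\theta,v)$ holds for $\mu$-almost every $\theta$ as soon as, for every $\ep>0$,
\begin{equation}\label{goal}
\sum_{y\in\mathcal R_Q}F_{\lfloor v\log_bQ\rfloor}(y)\ll Q^{vD(v)+\ep}.
\end{equation}

\subsection{The middle-third set}

We prove Theorem \ref{third}. Here and in Lemma \ref{holder} we apply H\"older's inequality to blocks of digits, a device known from the study of integers with missing digits in arithmetic progressions, see \cite{DM}.

Let $n=\log_3Q$, $a=\lfloor0.65n\rfloor$, $a'=\lfloor1.35n\rfloor$ and $L=3a+2a'$. Suppose that $\theta\in K$ and $\chi_L(\theta+y)=1$. Subtracting the digits of $\theta$ from those of a point of $K$ near $\theta+y$, we find $\omega\in\{-1,0,1\}^L$ such that
\begin{equation}\label{balanced}
\Big\|y-2\sum_{t\le L}\omega_t3^{-t}\Big\|\le2\cdot3^{-L},
\end{equation}
and $\theta_t=1-\omega_t$ whenever $\omega_t\ne0$. For given $y$, only $O(1)$ words $\omega$ satisfy \eqref{balanced}. If there is none, then $F_L(y)=0$ and we discard $y$. Otherwise choose one with the fewest non-zero entries. Cut it into five blocks of lengths $a,a',a,a',a$, having $n_1,\dots,n_5$ non-zero entries. Then $F_L(y)\ll2^{-(n_1+\dots+n_5)}$, and this bound equals
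$$(8^{-n_1}4^{-n_2})^{1/3}\,(4^{-n_2}8^{-n_3})^{1/6}\,(8^{-n_3}4^{-n_4})^{1/6}\,(4^{-n_4}8^{-n_5})^{1/3}.$$
Two consecutive blocks starting after position $i$ determine $3^iy$ modulo $1$ up to $O(3^{-a-a'})=O(Q^{-2})$. By Lemma \ref{farey}, they leave $O(1)$ choices for $y\in\mathcal F_Q$. So each of the four brackets has sum $O((1+2/8)^a(1+2/4)^{a'})$ over $y$. Now
$$0.65\log_3(5/4)+1.35\log_3(3/2)<0.6303<\kappa.$$
H\"older's inequality and monotonicity give $S(Q,L)\ll Q^\kappa$ for all $L\ge4.65\log_3Q$.

In Lemma \ref{coprime} we have $q_0=3^{m(q_0)}$, so \eqref{goal} follows for every $v>4.65$. Together with Lemma \ref{badic}, this shows that Theorem \ref{crit} applies with $J=(4.65,\infty)$ for $\mu$-almost every $\theta$. \qed

\subsection{Few missing digits: the moment estimates}

From now on $h\le b^{1/10}$, and $b$ exceeds a sufficiently large absolute constant. In particular
$$\rho\le b^{-0.9},\qquad \kappa\ge0.99,\qquad b/(60h)\ge400+\log_2b.$$
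The symbol $\E$ now denotes the average over $(y,y')\in\mathcal F_Q^2$. Put
$$G_L(y,y')=M_L^2\int\chi_L(\theta+y)\chi_L(\theta+y')\,d\mu(\theta).$$
The point of the next proposition is that $M_L$ is allowed to exceed $Q$.

\begin{proposition}\label{moments}
Let $Q$ be large, $L\ge16\log_bQ$ and $M_L\le Q^{1.01}$. Then
\begin{equation}\label{first}
M_L\,\E\, F_L(y)\gg1,
\end{equation}
and, uniformly for integers $0\le j\le2\log_bQ$,
\begin{equation}\label{second}
\E\big[G_L(y,y')\one_{\|y-y'\|\le b^{-j}}\big]\ll N^{-j}+Q^{-0.01}.
\end{equation}
\end{proposition}

We need four lemmas. For a bounded Borel function $R$ on $\T^2$, write $\Delta(R)=\E R-\iint R$. Define
$$T_r(y,y')=\int_\T\Phi_r(\theta)\Phi_r(\theta+y)\Phi_r(\theta+y')\,d\theta .$$

\begin{lemma}\label{disc}
Fix $B\ge1$ and let $1\le M\le Q$. Let $w,u,u':\T\to\mathbb C$ be bounded by $M$, with $L^1$ norms at most $1$. Assume that $u$ and $u'$ have total variation at most $Q^B$. Then $R(y,y')=\int w(\theta)u(\theta+y)u'(\theta+y')\,d\theta$ satisfies $\Delta(R)\ll MQ^{-1+\ep}$.
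\end{lemma}

\begin{proof}
Write $\E\, u(\theta+y)=\int u+\delta(\theta)$, and define $\delta'$ likewise. We apply \eqref{decay}, using $\|u\|_2^2\le M$ for the frequencies $|k|\le Q^{4B}$ and $|\widehat u(k)|\le Q^B/|k|$ for the others. This gives $\|\delta\|_2^2\ll MQ^{-2+\ep}$, and the same bound holds for $\delta'$. Now
$$\Delta(R)=\int w\cdot\Big(\delta\int u'+\delta'\int u+\delta\delta'\Big).$$
Since $\|w\|_2^2\le M$ and $\|w\|_\infty\le M$, this is $O(MQ^{-1+\ep}+M^2Q^{-2+\ep})$.
\end{proof}

\begin{lemma}\label{flat}
Let $\eta=h/N$. For every $r\ge1$,
$$\sum_{k\bmod b^r}|\widetilde\Phi_r(k)|^{5/2}\le M_r^{2\eta^{1/4}},\qquad \sum_{k,k'\in\Z}|\widehat T_r(k,k')|^{5/3}\le M_r^{4\eta^{1/4}}.$$
\end{lemma}

\begin{proof}
Fix $\xi\in\R$. The $b$ numbers $p_d=|N^{-1}\sum_{a\in\A}e(-a(\xi+d)/b)|^2$ lie in $[0,1]$, and their sum is $1+\eta$ by Parseval's identity. By convexity, $\sum_dp_d^{5/4}\le1+\eta^{5/4}$. Lemma \ref{blocks} bounds the first sum by $\exp(r\eta^{5/4})$, and $r\eta\le2\log M_r$.

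It follows that $\sum_{k\in\Z}|\widehat\Phi_r(k)|^{5/2}\le M_r^{2\eta^{1/4}}$. We have $\widehat T_r(k,k')=\widehat\Phi_r(k)\widehat\Phi_r(k')\widehat\Phi_r(-k-k')$. The second bound is Young's inequality $\sum a(k)a(k')a(-k-k')\le\|a\|_{3/2}^3$ for $a=|\widehat\Phi_r|^{5/3}$.
\end{proof}

The next lemma uses no Fourier analysis. It prevents a few exceptional fractions from dominating the averages.

\begin{lemma}\label{holder}
If $Q$ is large and $M_m\le Q^{0.884}$, then, uniformly in $\alpha,\alpha'\in\T$,
$$\E\, T_m(y+\alpha,y'+\alpha')^2\ll Q^{0.001}.$$
Consequently $\iint T_m^2\ll Q^{0.001}$.
\end{lemma}

\begin{proof}
For $d\in\Z/b\Z$ let $o(d)=\#(H\cap(H-d))/h$. Then $\sum_do(d)=h$. Put
\begin{align*}
X_1(d)&=\min\big(1,\ o(d)+o(d+1)\big),\\
X_2(d,d')&=\min\Big(1,\ o(d')+o(d'+1)+\sum_{|c|\le1}o(d-d'+c)\Big),
\end{align*}
and $X=X_1+X_2$. The mean of $X_1$ over $d$ is at most $2\rho$. For each $d$, the mean of $X_2$ over $d'$ is at most $5\rho$.

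Let $x,x'\in\T$, and let $\theta$ be uniform in $E_m$. Then $T_m(x,x')$ is $M_m^2$ times the probability that $\theta+x$ and $\theta+x'$ both lie in $E_m$. Reveal the digits of $\theta$ from right to left. The digits beyond position $t$ determine the digits of both sums beyond $t$, and also the carries $c,c'\in\{0,1\}$ into position $t$. Put $d=x_t+c$ and $d'=x'_t+c'$. Both sums have their $t$-th digit in $\A$ with conditional probability
$$\frac{b-\#\big(H\cup(H-d)\cup(H-d')\big)}N\le\frac{b-3h+hX(x_t,x'_t)}N .$$
Since $1-3\rho\le(1-\rho)^3$, the right side multiplied by $(b/N)^2$ is at most $1+\rho_1X(x_t,x_t')$, where $\rho_1=\rho(1-\rho)^{-3}$. Hence
$$T_m(x,x')^2\le\exp\Big(2\rho_1\sum_{t\le m}X(x_t,x'_t)\Big).$$

Cover $\{1,\dots,m\}$ by $p=\lceil m/l\rceil$ consecutive blocks of length $l=\lfloor2\log_bQ\rfloor$. For each $i\ge0$, the points $b^i(y+\alpha)$, $y\in\mathcal F_Q$, are $Q^{-2}$-separated. So on any block the digits of $y+\alpha$ form a given word with probability $O(b^{-l})$, and the same holds, independently, for $y'+\alpha'$. H\"older's inequality with $p$ equal exponents gives
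$$\E\, T_m(y+\alpha,y'+\alpha')^2\ll\Big(b^{-2}\sum_{d,d'}e^{\lambda X(d,d')}\Big)^l,\qquad\lambda=2\rho_1p.$$
We have $\rho m\le\log M_m\le0.884\log Q$. Thus $\lambda\le0.89\log b$ when $b$, and then $Q$, are large. As $0\le X_i\le1$, we have $e^{\lambda X_i}\le1+b^{0.89}X_i$. The bracket is therefore at most
$$(1+2\rho b^{0.89})(1+5\rho b^{0.89})\le\exp(7b^{-0.01}),$$
and its $l$-th power is at most $Q^{0.001}$ for large $b$. The last statement follows by integrating in $\alpha$ and $\alpha'$.
\end{proof}

\begin{lemma}\label{trunc}
Fix $B\ge1$. Let $U,V$ be bounded real Borel functions on $\T^2$. Assume the following, uniformly for the characters $\psi(y,y')=e(ky+k'y')$ with $|k|,|k'|\le2Q^B$:
\begin{enumerate}
\item[(a)] $\sum|\widehat U|^{5/3}\ll Q^{0.001}$, and $|\widehat U|<Q^{-0.12}$ outside $[-Q^B,Q^B]^2$;
\item[(b)] $\Delta(U^2)\ll Q^{-0.2}$, $\Delta(U\psi)\ll Q^{-0.2}$ and $\Delta(V\psi)\ll Q^{-0.11}$;
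\item[(c)] $\E V^2+\iint V^2\ll Q^{0.001}$.
\end{enumerate}
Then $\Delta(UV)\ll Q^{-0.01}$.
\end{lemma}

\begin{proof}
Let $P$ be the real trigonometric polynomial formed by the Fourier coefficients of $U$ of modulus at least $Q^{-0.12}$, and let $R=U-P$. By (a),
$$\sum|\widehat P|\ll Q^{0.08+0.001},\qquad \iint R^2\ll Q^{-0.04+0.001}.$$
By (b) and \eqref{decay}, $\Delta(R^2)=\Delta(U^2)-2\Delta(UP)+\Delta(P^2)\ll Q^{-0.1}$. So $\E R^2\ll Q^{-0.039}$ as well. By (c) and the Cauchy--Schwarz inequality, both $\E(RV)$ and $\iint RV$ are $O(Q^{-0.019})$. Finally $\Delta(PV)\ll Q^{0.081-0.11}$ by (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
Put $\ell=\lceil L/8\rceil$ and $m=L-\ell$. Then
\begin{equation}\label{sizes}
M_\ell^6\ll Q^{0.76},\qquad M_m\le Q^{0.884},\qquad j\le\ell,\qquad b^L\le Q^{O(1)}.
\end{equation}
By the last bound, all variations and frequencies below are at most $Q^{O(1)}$.

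\smallskip
\emph{Step 1: a majorant for $G_L$.} Put $\Psi_r(x)=\sum_{|i|\le3}\Phi_r(x+ib^{-r})$, so that $\Psi_r\ge M_r$ on the closed $2b^{-r}$-neighbourhood of $K$. Let
$$\Gamma_r(y,y')=\int\Phi_r(\theta)\Psi_r(\theta+y)\Psi_r(\theta+y')\,d\theta .$$
This is a sum of $49$ translates of $T_r$.

Let $\theta\in K$ satisfy $\chi_L(\theta+y)=1$. Let $\theta'$ be any point of the $b$-adic interval coded by the first $\ell$ digits of $\theta$, and $\theta''$ any point of the interval coded by its next $m$ digits. Then $\Psi_\ell(\theta'+y)\ge M_\ell$ and $\Psi_m(\theta''+b^\ell y)\ge M_m$. Choose $\theta$ according to $\mu$, and $\theta',\theta''$ uniformly in their intervals. Then $\theta'$ and $\theta''$ are independent, with densities $\Phi_\ell$ and $\Phi_m$. Hence
$$G_L(y,y')\le\Gamma_\ell(y,y')\,\Gamma_m(b^\ell y,b^\ell y').$$

Let $n_j=\lceil b^j/4\rceil$ and $\Lambda(t)=\frac{\pi^2}4\big(\frac{\sin\pi n_jt}{n_j\sin\pi t}\big)^2$. This multiple of a Fej\'er kernel satisfies $\sum|\widehat\Lambda|\ll1$ and $\Lambda(t)\ll(1+b^j\|t\|)^{-2}$, and $\Lambda(t)\ge1$ for $\|t\|\le b^{-j}$. The left side of \eqref{second} is thus at most $\E(UV)$, where
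$$U=\Gamma_\ell,\qquad V(y,y')=\Gamma_m(b^\ell y,b^\ell y')\Lambda(y-y').$$

\emph{Step 2: proof of \eqref{second}.} We check the hypotheses of Lemma \ref{trunc}. Part (a) follows from Lemma \ref{flat}, since $\eta\to0$ as $b\to\infty$, and from $|\widehat\Phi_\ell(k)|\le \min(1,b^\ell/|k|)$. Part (c) follows from Lemma \ref{holder}, since multiplication by $b^\ell$ permutes $\mathcal F_Q$.

For (b), the function $\frac1{49}\Gamma_m(b^\ell y,b^\ell y')e(ky+k'y')$ has the form of Lemma \ref{disc} with $M=M_m$ and
\begin{gather*}
w(x)=\Phi_m(b^\ell x)e(-(k+k')x),\\
u(x)=\tfrac17\Psi_m(b^\ell x)e(kx),\qquad u'(x)=\tfrac17\Psi_m(b^\ell x)e(k'x).
\end{gather*}
Expanding $\Lambda$, we get $\Delta(V\psi)\ll M_mQ^{-1+\ep}\ll Q^{-0.11}$. In the same way $\Delta(U\psi)\ll M_\ell Q^{-1+\ep}$. The function $U^2$ is the integral over $t\in\T$ of functions of the same form, with $w(x)=\Phi_\ell(x)\Phi_\ell(x+t)$ and $u(x)=u'(x)=\Psi_\ell(x)\Psi_\ell(x+t)$. After dividing each of these three by $49M_\ell^2$, we may apply Lemma \ref{disc} with $M=1$. So $\Delta(U^2)\ll M_\ell^6Q^{-1+\ep}\ll Q^{-0.2}$. Lemma \ref{trunc} now gives
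$$\E(UV)=\iint UV+O(Q^{-0.01}).$$

To bound the integral, fix $\theta$ and the two shifts in the definition of $\Gamma_\ell$. The resulting function of $(y,y')$ is $M_\ell^2$ times the indicator function of $N^{2\ell}$ squares of side $b^{-\ell}$, indexed by the pairs $(z,z')\in\A^\ell\times\A^\ell$. On each square, $\Gamma_m(b^\ell y,b^\ell y')$ has mean $49$ by periodicity. Moreover $y-y'$ is within $O(b^{-\ell})$ of $x-x'$ there, for all $x\in K_z$ and $x'\in K_{z'}$. Since $j\le\ell$ and arcs of length $r$ have $\mu$-measure $O(r^\kappa)$,
$$\iint UV\ll\iint(1+b^j\|x-x'\|)^{-2}\,d\mu(x)\,d\mu(x')\ll N^{-j}.$$

\emph{Step 3: a minorant for $F_L$.} Let $w(x)=2\Phi_\ell(x)\one_{\{b^\ell x\}<1/2}$, where $\{\cdot\}$ is the fractional part. We now take
$$U(y)=\int w(\theta)w(\theta+y)\,d\theta,\qquad V(y)=\int\Phi_m(\theta)\Phi_m(\theta+b^{\ell+1}y)\,d\theta .$$
Let $a$ be uniform among the integers written with $\ell$ digits from $\A$. Let $p(r)$ be the probability that $a+r\bmod b^\ell$ is again such an integer. With $r=\lfloor b^\ell y+1/2\rfloor$, direct computation gives
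\begin{equation}\label{tent}
U(y)=2M_\ell\,p(r)\big(1-2\|b^\ell y\|\big).
\end{equation}

Let $\theta'$ be uniform in $E_{L+1}$. If $\theta'+y\in E_{L+1}$, then $\chi_L(\theta+y)=1$ for all $\theta$ in the cylinder coded by the first $L+1$ digits of $\theta'$. So $F_L(y)$ is at least the probability that $\theta'+y\in E_{L+1}$.

We estimate this probability from right to left. The digits of $\theta'+y$ in positions $\ell+2,\dots,L+1$ lie in $\A$ with probability $V(y)/M_m$. Next we ask $\theta'_{\ell+1}$ to be among the $\lfloor b/2\rfloor$ smallest digits if $\{b^\ell y\}<1/2$, and among the $\lfloor b/2\rfloor$ largest otherwise. We also ask the digit of $\theta'+y$ in position $\ell+1$ to lie in $\A$. The conditional probability of this is at least $(\lfloor b/2\rfloor-2h)/N\ge1/4$. It forces $\lfloor b^\ell(\theta'+y)\rfloor=\lfloor b^\ell\theta'\rfloor+r$, so the first $\ell$ digits of the sum then lie in $\A$ with probability $p(r)$. By \eqref{tent},
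$$M_LF_L(y)\ge U(y)V(y)/8 .$$

\emph{Step 4: proof of \eqref{first}.} We apply Lemma \ref{trunc} to these $U$ and $V$, viewed as functions of $(y,y')$. Part (a) follows from Lemma \ref{flat}, because $\widehat U(k)=|\widetilde\Phi_\ell(k)|^2\sinc^2(k/(2b^\ell))$. Part (b) is checked as in Step 2, with $u'=1$. Part (c) follows from Lemma \ref{holder} and Jensen's inequality, because $V(y)=\int T_m(b^{\ell+1}y,y'+\alpha')\,d\alpha'$.

By \eqref{tent}, $U\ge M_\ell\, p(r)$ on the interval $|b^\ell y-r|\le1/4$. This interval contains $\lfloor b/2\rfloor$ periods of $V$, which has mean $1$. Also $M_\ell\, p(r)$ has mean $1$ over $r\bmod b^\ell$. Hence $\int UV\ge1/4$, and \eqref{first} follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Theorem \ref{crit}, it suffices to fix a rational $v>2$ and to prove $\mathcal C_1(\theta,v)$ and $\mathcal C_2(\theta,v)$ for $\mu$-almost every $\theta$. By Proposition \ref{sieve}, we may assume that $v\ge400+\log_2b$.

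\smallskip
\emph{Condition $\mathcal C_1$.} Put $Z(\theta)=M_L\,\E\,\chi_L(\theta+y)$. Under the hypotheses of Proposition \ref{moments}, taking $j=0$, we have
\begin{equation}\label{Z}
1\ll\Big(\int Z\,d\mu\Big)^2\le\int Z^2\,d\mu\ll1 .
\end{equation}
In particular $S(Q,L)\ll Q^2/M_L$. When $M_L>Q^{1.01}$ we use monotonicity, and compare with the largest $L_0$ such that $M_{L_0}\le Q^{1.01}$. This $L_0$ exceeds $16\log_bQ$ for large $Q$, since $\kappa\ge0.99$. Bounded values of $Q$ are treated by $F_L\le1$. We obtain
$$S(Q,L)\ll Q^2/M_L+Q^{0.99}\qquad\text{for all }Q\ge1,\ L\ge16\log_bQ .$$
Now let $L=\lfloor v\log_bQ\rfloor$ with $Q$ large. In Lemma \ref{coprime} we have $L-m(q_0)\ge16\log_bQ$ and $M_{m(q_0)}\le2^{m(q_0)}\le q_0$. Therefore
$$\sum_{y\in\mathcal R_Q}F_L(y)\ll\sum_{q_0}q_0^\kappa\Big(\frac{Q^2}{q_0M_L}+\Big(\frac Q{q_0}\Big)^{0.99}\Big)\ll Q^\ep\big(Q^{2-v(1-\kappa)}+Q^\kappa\big).$$
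This is \eqref{goal}.

\smallskip
\emph{Condition $\mathcal C_2$.} By Lemma \ref{badic} we may assume that $v<v_c$. Put $s=D(v)=\kappa-1+2/v$, so that $0<s\le1/200$. For large $L$ take $Q=b^{L/v}$. Then $M_L=Q^{v(1-\kappa)}\le Q^{2-\kappa}\le Q^{1.01}$, so Proposition \ref{moments} applies. Consider the energy
$$W(\theta)=M_L^2\sum_{j=0}^Lb^{js}\,\E\big[\chi_L(\theta+y)\chi_L(\theta+y')\one_{\|y-y'\|\le b^{-j}}\big].$$
By \eqref{second}, the terms with $j\le2\log_bQ$ contribute $O(1+Q^{2s-0.01})=O(1)$ to $\int W\,d\mu$. In the other terms $y=y'$. By \eqref{Z}, they contribute $O(b^{Ls}M_LQ^{-2})=O(1)$. The Paley--Zygmund inequality, applied with \eqref{Z}, and Markov's inequality now give $c>0$, independent of $L$, such that
\begin{equation}\label{good}
\mu\{\theta:\ Z(\theta)\ge c,\ W(\theta)\le1/c\}\ge c .
\end{equation}

Let $\theta$ belong to this set. For each $y\in\mathcal F_Q$ with $\chi_L(\theta+y)=1$, choose $z\in\A^L$ such that $K_z$ is within $b^{-L}$ of $\theta+y$, and put mass $M_L/\#\mathcal F_Q$ on $z$. The resulting measure $\sigma$ has total mass $Z(\theta)$. Write $\sigma(u)$ for the mass of the words starting with $u$, and $z|_j$ for the prefix of $z$ of length $j$. If the words chosen for $y$ and $y'$ share a prefix of length $j\ge1$, then $\|y-y'\|\le3b^{-j}\le b^{1-j}$. Hence
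$$\sum_{z\in\A^L}\sigma(z)\sum_{j=0}^Lb^{js}\sigma(z|_j)\le(1+b)W(\theta).$$
The words $z$ for which the inner sum is at most $2(1+b)/c^2$ therefore carry mass at least $c/2$. Let $\pi$ be the normalized restriction of $\sigma$ to these words. It satisfies both requirements of $\mathcal P(\theta,v,s,C)$ at level $L$, with $C=4(1+b)/c^3$ and $B=1$.

By \eqref{good}, the $\theta$ for which this happens for infinitely many $L$ have measure at least $c$. So $\mathcal P(\theta,v,s,C)$ has positive probability. This property is invariant under rational translations, hence under changing finitely many digits of $\theta$. By Kolmogorov's zero--one law it holds $\mu$-almost everywhere. As $\mu$ is invariant under multiplication by $b$, almost every $\theta$ satisfies $\mathcal P(b^m\theta,v,s,C)$ for all $m\ge0$. This gives $\mathcal C_2(\theta,v)$ and completes the proof. \qed

\begin{thebibliography}{99}

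\bibitem{BS} J. Barral, S. Seuret, A localized Jarn\'ik--Besicovitch theorem. Adv. Math. {\bf 226} (2011), 3191--3215.

\bibitem{BHZ} T. B\'enard, W. He, H. Zhang, Khintchine dichotomy for self-similar measures. arXiv:2409.08061.

\bibitem{Be} A.S. Besicovitch, Sets of fractional dimensions (IV): on rational approximation to real numbers. J. London Math. Soc. {\bf 9} (1934), 126--131.

\bibitem{BP} C.J. Bishop, Y. Peres, Fractals in Probability and Analysis. Cambridge University Press (2017).

\bibitem{Bo} J. Bourgain, Prescribing the binary digits of primes. Israel J. Math. {\bf 194} (2013), 935--955.

\bibitem{BD} Y. Bugeaud, A. Durand, Metric Diophantine approximation on the middle-third Cantor set. J. Eur. Math. Soc. {\bf 18} (2016), 1233--1272.

\bibitem{Ch} S. Chen, The Hausdorff dimension of the intersection of $\psi$-well approximable numbers and self-similar sets. arXiv:2510.17096.

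\bibitem{CVY} S. Chow, P.P. Varj\'u, H. Yu, Counting rationals and diophantine approximation in missing-digit Cantor sets. arXiv:2402.18395.

\bibitem{DM} C. Dartyge, C. Mauduit, Nombres presque premiers dont l'\'ecriture en base $r$ ne comporte pas certains chiffres. J. Number Theory {\bf 81} (2000), 270--291.

\bibitem{HL1} Y. He, L. Liao, Jarn\'ik-type theorem for self-similar sets. arXiv:2602.01307.

\bibitem{HL2} Y. He, L. Liao, Hausdorff dimension of $\tau$-approximable points on self-similar sets in $\mathbb R^d$. arXiv:2608.15686.

\bibitem{Ja} V. Jarn\'ik, Diophantische Approximationen und Hausdorffsches Mass. Mat. Sbornik {\bf 36} (1929), 371--382.

\bibitem{Ka} R. Kaufman, On the theorem of Jarn\'ik and Besicovitch. Acta Arith. {\bf 39} (1981), 265--267.

\bibitem{LSV} J. Levesley, C. Salp, S. Velani, On a problem of K. Mahler: Diophantine approximation and Cantor sets. Math. Ann. {\bf 338} (2007), 97--118.

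\bibitem{Ma} K. Mahler, Some suggestions for further research. Bull. Austral. Math. Soc. {\bf 29} (1984), 101--108.

\bibitem{PV} A. Pollington, S. Velani, Metric Diophantine approximation and ``absolutely friendly'' measures. Selecta Math. {\bf 11} (2005), 297--307.

\bibitem{Yu} H. Yu, Rational points near self-similar sets. arXiv:2101.05910.

\end{thebibliography}
\end{document}
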